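\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\proj}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\vP}{\vec P}
\newcommand{\vS}{\vec S}
\newcommand{\vt}{\vec t}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Frobenius and accessory parameters]
{Frobenius and accessory parameters.\\ Totally degenerate Fuchsian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 12H25; Secondary 34M55, 34M56, 11S80}

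\begin{abstract}
We solve Dwork's accessory parameter problem for the Fuchsian systems underlying Painlev\'e VI and its higher analogs, when the singular points have distinct $p$-adic absolute values and the exponents are generic. The solvable systems are parametrized by $p$-adic integers and gluing constants. In these coordinates the Frobenius pull-back is given by a product of values of Morita's gamma function. We continue the corresponding Painlev\'e transcendents to the whole $p$-adic unit disc, and give a criterion for a Frobenius structure.
\end{abstract}

\maketitle

\section*{Introduction}

Let $p$ be an odd prime and $K=\C_p$. Consider a Fuchsian system of rank $n$ over $K$,
\begin{equation*}
 \frac{dY}{dx}=Y\left(\frac{A_0}{x}+\sum_{k=1}^m\frac{A_{t_k}}{x-t_k}\right),
 \qquad \operatorname{rank}A_{t_k}=1 .
\end{equation*}
After the points $t_k$ and the local exponents are fixed, it still depends on $2(n-1)(m-1)$ {\it accessory parameters}. The case $m=1$ is the hypergeometric equation. The case $n=m=2$ is the linear system of Painlev\'e VI, and includes Heun's equation.

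The system is {\it solvable\/} if, for every $r>0$, its solutions at a generic point of absolute value $r$ converge in a disc of radius $r$. There are two basic questions.
\begin{enumerate}
\item For which accessory parameters is the system solvable?
\item How does the pull-back by $x\mapsto x^p$ act on these parameters, and which are fixed by one of its iterates?
\end{enumerate}
The first is Dwork's accessory parameter problem \cite{Dw4,Be}. The second asks for the Frobenius structures.

For $m=1$ there are no accessory parameters, and Dwork computed the Frobenius matrix in terms of Morita's function $\Gamma_p$ \cite{Dw1,Dw3}; see also \cite{Ke2,AH}. Much less is known for $m\ge2$. Dwork studied the first question modulo $p$ \cite{Dw4}. Beukers studied it for Heun equations with unipotent local monodromy whose singular points stay distinct modulo $p$ \cite{Be}. The work closest to ours is that of Mochizuki \cite{Mo} and Wakabayashi \cite{Wa}, who glue three-point connections over totally degenerate curves, in characteristic $p$ and modulo powers of $p$. For special exponents, the Frobenius self-map modulo $p$ was computed in \cite{SYZ}. Other arithmetic aspects of isomonodromy are treated in \cite{An,BM,LL}. We know of no earlier formula for the action of Frobenius on accessory parameters in characteristic $0$ with general exponents.

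We answer the two questions when $0<|t_1|<\dots<|t_m|$. A solvable system then has $n$ exponents in $\Z_p$ on each annulus $|t_k|<|x|<|t_{k+1}|$. We assume that the exponents of each annulus have non-Liouville differences, and that neighboring annuli have no common exponent modulo $\Z$. We show that all such exponents occur, and that the systems with given exponents are classified by gluing constants $S_k$ (Theorem~\ref{thm:class}). If the exponents are distinct, $S_k$ consists of one number $S_k(\sigma)\in K^\times$ for each exponent $\sigma$ of the $k$th annulus, up to a common factor. Frobenius acts by
\begin{equation*}
 \sigma\longmapsto p\sigma,\qquad
 S_k(\sigma)\longmapsto S_k(\sigma)\,
 \frac{\prod_\alpha\Gamma_p(p\sigma-p\alpha)\prod_\beta\Gamma_p(p\sigma-p\beta)}
      {\prod_\lambda\Gamma_p(p\sigma-p\lambda)^2},
\end{equation*}
where $\alpha$, $\lambda$, $\beta$ run over the exponents of the annuli $k-1$, $k$, $k+1$ (Theorem~\ref{thm:frob}). For Painlev\'e VI, $\sigma$ and $S$ are the usual asymptotic data at $t=0$. The corresponding solution is meromorphic in the whole disc $|t|<1$ (Theorem~\ref{thm:schl}), and the solvable Heun equations are the zeros of an explicit determinant (Corollary~\ref{cor:heun}). For distinct rational exponents we determine all the isomonodromic families of these systems that have a Frobenius structure (Theorem~\ref{thm:fixed}).

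The decomposition into hypergeometric pieces is well known over $\C$. It underlies Jimbo's asymptotic formula \cite{Ji}, and our formula is a $p$-adic counterpart of his. The determinant is the $p$-adic version of the one in \cite{GL,CGL,GIL}.

We do not settle Dwork's problem in full. Singular points that stay distinct modulo $p$, which is the setting of \cite{Be}, are not covered. Neither are Liouville exponents, nor neighboring annuli with a common exponent.

Here is the plan. In \S\ref{sec:solv} we collect what we need on $p$-adic differential equations. In \S\ref{sec:hyp} we study the hypergeometric pieces, and in \S\ref{sec:glue} we glue them and prove the classification. The Frobenius formula is proved in \S\ref{sec:frob}. The applications are in \S\S\ref{sec:schl}, \ref{sec:fixed}.

\section{Solvable modules}\label{sec:solv}

We normalize $|p|=1/p$ and put $\theta=x\,d/dx$. Annuli are centered at $0$ unless we say otherwise. By rigid GAGA \cite{FP}, analytic vector bundles with logarithmic connection on $\proj^1$ are algebraic, and meromorphic maps between them are rational. We often use the following fact. On a connected domain where two connections of the same rank have no pole, a horizontal map between them is invertible everywhere or nowhere. Indeed, its determinant satisfies a first order linear equation.

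Let $M$ be a differential module over $K(x)$, and let $G_j$ be the matrix of $(d/dx)^j/j!$ in some basis. Let $|\ |_r$ be the Gauss norm of radius $r$. We say that $M$ is {\it solvable at $r$\/} if
\[
 \limsup_{j\to\infty}|G_j|_r^{1/j}\le 1/r,
\]
and {\it solvable\/} if this holds for all $r>0$. The same definition applies to free modules on an annulus. The condition is unchanged by a rational or analytic change of basis, because $|f^{(j)}/j!|_r\le r^{-j}|f|_r$.

\begin{Lemma}\label{lem:closed}
The set of $r>0$ at which $M$ is solvable is closed.
\end{Lemma}

\begin{proof}
Let $D$ be a common denominator of the entries of $G_1$. Then $D^jG_j$ is a polynomial of degree at most $cj$, for a constant $c$. Hence
$|D^jG_j|_r\le\max(1,r/r')^{cj}|D^jG_j|_{r'}$. Take $j$th roots, let $j\to\infty$, and then let $r'\to r$.
\end{proof}

A number $a\in\Z_p$ is {\it non-Liouville\/} if $|a+j|^{1/|j|}\to1$ as the integer $j$ tends to $\pm\infty$. Rational numbers have this property, and it is preserved by $a\mapsto pa$. An {\it exponent\/} is a monic polynomial $P(z)$ of degree $n$ with roots in $\Z_p$, such that every difference of two roots is non-Liouville and is not a nonzero integer. Multiple roots are allowed. We write $P\sim\wt P$ if the roots agree modulo $\Z$, with multiplicities.

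Put $R_P=K[z]/(P)$. Let $E(P)$ be the trivial bundle $R_P\otimes\cO$ with the connection in which $x\,d/dx$ acts as $\theta+z$.

\begin{Lemma}\label{lem:euler}
\textup{(1)} $E(P)$ is solvable.

\textup{(2)} On any open annulus, the ring of horizontal endomorphisms of $E(P)$ is $R_P$.

\textup{(3)} If $E(P)\cong E(\wt P)$ on an open annulus, then $P\sim\wt P$.
\end{Lemma}

\begin{proof}
For $a\in\Z_p$ and $j\ge1$ we have
\begin{equation}\label{eq:binom}
 \Bigl|\,\text{coefficient of $h^l$ in }\binom{a+h}{j}\Bigr|\le j^l .
\end{equation}
This follows from $\binom{a+h}j=\sum_i\binom a{j-i}\binom hi$ and $\binom hi=\pm\frac hi\prod_{0<k<i}(1-h/k)$ for $i\ge1$. The matrix of $x^j(d/dx)^j/j!$ is the multiplication by $\binom zj$, so (1) follows.

A map $\sum u_jx^j\colon E(P)\to E(\wt P)$ is horizontal if and only if $(z+j)u_j=u_jz$ for all $j$. Then $u_j$ sends the generalized eigenspace of a root $\sigma$ to that of $\sigma-j$. This gives (3). If $\wt P=P$, only $u_0$ can be nonzero, and it is $R_P$-linear. This gives (2).
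\end{proof}

We quote two theorems. A free module on an open annulus that is solvable at every radius of the annulus has a {\it Christol--Mebkhout exponent}, which is an equivalence class of $n$-tuples in $\Z_p$.

\begin{Theorem}[\cite{CM}; {\cite[Theorem~13.6.1]{Ke1}}]\label{thm:CM}
If the entries of this tuple have non-Liouville differences, then the module has a basis in which $\theta$ acts by a constant matrix. The eigenvalues of the matrix agree with the tuple modulo $\Z$.
\end{Theorem}

Multiplying generalized eigenspaces by powers of $x$, we can make the characteristic polynomial equal to any exponent $P$ with these roots modulo $\Z$. We then say that the module {\it is solvable with exponent $P$\/} on the annulus.

\begin{Theorem}[\cite{Ch}; {\cite[\S13.7]{Ke1}}]\label{thm:transfer}
Let $M$ be a differential module over $K(x)$ that is solvable at $r=1$. Suppose that its only singularity in $|x-1|<1$ is a regular one at $x=1$, with local exponents in $\Q\cap\Z_p$. Then on $0<|x-1|<1$ it has a basis, meromorphic at $x=1$, in which $(x-1)\,d/dx$ acts by a constant matrix.
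\end{Theorem}

\section{Hypergeometric modules}\label{sec:hyp}

Let $P$, $Q$ be exponents and $\vt=(t_1,\dots,t_m)$. A differential module over $K(x)$ is {\it of type $(P,Q;\vt\,)$\/} if it is the generic fiber of a bundle with connection on $\proj^1$ such that
\begin{enumerate}
\item the only poles are logarithmic ones at $0,t_1,\dots,t_m,\infty$,
\item the residues at $t_1,\dots,t_m$ have rank at most $1$,
\item $\theta$ acts on the fibers at $0$ and $\infty$ with characteristic polynomials $P$ and $Q$.
\end{enumerate}

Let $H(P,Q)$ be the trivial bundle with basis $e,\theta e,\dots,\theta^{n-1}e$, with the connection defined by $P(\theta)e=xQ(\theta)e$. If $C_P$, $C_Q$ are the companion matrices, the matrix of $\theta$ is
\begin{equation}\label{eq:C}
 C(x)=C_Q+\frac{C_P-C_Q}{1-x}.
\end{equation}
So $H(P,Q)$ is of type $(P,Q;1)$.

Consider the recursion
\begin{equation}\label{eq:rec}
 P(z+j+1)\,c_{j+1}=Q(z+j)\,c_j\qquad(j\in\Z).
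\end{equation}
For $j\ne0$, $P(z+j)$ is invertible in $R_P$ and $Q(z+j)$ is invertible in $R_Q$. Hence there is a unique solution $c^-$ in $R_P$ with $c^-_0=1$ and $c^-_j=0$ for $j<0$. There is also a unique solution $c^+$ in $R_Q$ with $c^+_0=1$ and $c^+_j=0$ for $j>0$.

\begin{Proposition}\label{prop:psi}
The assignments $e\mapsto\sum_jc_j^\mp x^j$ define horizontal isomorphisms
\begin{gather*}
 \psi^-\colon H(P,Q)\to E(P)\quad\text{on }|x|<1,\\
 \psi^+\colon H(P,Q)\to E(Q)\quad\text{on }1<|x|\le\infty .
\end{gather*}
\end{Proposition}

\begin{proof}
Write $(a)_j=a(a+1)\cdots(a+j-1)$, and let $\alpha_i$, $\beta_i$ be the roots of $P$, $Q$. For $j\geq1$,
\[
 c^-_j=\prod_i\frac{(z-\beta_i)_j}{(z-\alpha_i+1)_j},\qquad
 c^+_{-j}=\prod_i\frac{(\alpha_i-z)_j}{(\beta_i-z+1)_j}.
\]
Expand at a root of $P$, respectively $Q$. Every factor then has the form $(a+h)_j$ with $a\in\Z_p$ and $h^n=0$. By \eqref{eq:binom}, the coefficients of $(a+h)_j/j!$ are at most $j^n$.

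For a factor in the denominator, put $d_j=\min_{0\le i<j}|a+i|$. Then $d_j>0$, and $d_j^{1/j}\to1$ because $a$ is non-Liouville. If the minimum is attained at $i_0$, then $|a+i|\ge|i-i_0|$ for all $i$. Therefore
\[
 |(a)_j|\ge d_j\,|i_0!\,(j-1-i_0)!|\ge d_j\,|j!| ,
\]
and the coefficients of $j!/(a+h)_j$ are at most $d_j^{-n}$. So the two series converge on the stated discs.

By \eqref{eq:rec} they define horizontal maps. At the center of each disc the map sends $\theta^ie$ to $z^i$. It is thus invertible there, and hence on the whole disc.
\end{proof}

We call $P$ and $Q$ {\it disjoint\/} if they have no common root modulo $\Z$. The following is Levelt's rigidity theorem in the form that we need.

\begin{Proposition}\label{prop:rigid}
Let $P$, $Q$ be disjoint. Then $H(P,Q)$ is irreducible over $K(x)$, and so its horizontal endomorphisms are scalars. Every module of type $(P,Q;1)$ is isomorphic to it over $K(x)$.
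\end{Proposition}

\begin{proof}
The statement is algebraic, so we may choose a field isomorphism $K\cong\C$. Let $T$ be the local monodromy at $x=1$ of a module of type $(P,Q;1)$. In a local frame at $x=1$, replace the residue $A$ by $cA$. For general $c\in\C$ the new monodromy is conjugate to $\exp(\pm2\pi\sqrt{-1}\,cA)$. Letting $c\to1$, we get $\operatorname{rank}(T-1)\le1$.

The monodromies along a small and a large circle around $0$ differ by the factor $T$. They have no common eigenvalue, so $T\neq1$. By \cite[Proposition~3.3, Theorem~3.5]{BH}, two invertible matrices that differ by a pseudo-reflection and have no common eigenvalue generate an irreducible group, and are determined up to simultaneous conjugation by their characteristic polynomials. The Riemann--Hilbert correspondence finishes the proof.
\end{proof}

\section{Gluing}\label{sec:glue}

From now on $0<|t_1|<\dots<|t_m|$. Put
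\begin{gather*}
 V_0=\{|x|<|t_1|\},\qquad V_m=\{|t_m|<|x|\le\infty\},\\
 V_k=\{|t_k|<|x|<|t_{k+1}|\}\quad(0<k<m).
\end{gather*}
The sets $U_k=V_{k-1}\cup\{|x|=|t_k|\}\cup V_k$, $1\le k\le m$, form an admissible covering of $\proj^1$.

A {\it chain\/} is a sequence $\vP=(P_0,\dots,P_m)$ of exponents in which consecutive members are disjoint. Let $H_k$ be the pull-back of $H(P_{k-1},P_k)$ by $x\mapsto x/t_k$. This substitution preserves $\theta$, so Proposition~\ref{prop:psi} gives isomorphisms
\[
 \psi_k^-\colon H_k\to E(P_{k-1})\ \text{ on }|x|<|t_k|,\qquad
 \psi_k^+\colon H_k\to E(P_k)\ \text{ on }|x|>|t_k| .
\]
Let $\vS=(S_1,\dots,S_{m-1})$ with $S_k\in R_{P_k}^\times$. We glue $H_k|_{U_k}$ to $H_{k+1}|_{U_{k+1}}$ over $V_k$ by the rule
\begin{equation}\label{eq:glue}
 \psi_k^+=S_k\,\psi_{k+1}^- .
\end{equation}
The result is a bundle with logarithmic connection $\cE(\vP,\vS,\vt\,)$ on $\proj^1$. Let $M(\vP,\vS,\vt\,)$ be its generic fiber.

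\begin{Theorem}\label{thm:class}
Let $\vP$ be a chain.

\textup{(1)} $M(\vP,\vS,\vt\,)$ is a solvable module of type $(P_0,P_m;\vt\,)$. It determines each $P_k$ up to $\sim$.

\textup{(2)} Let $M$ be of type $(P_0,P_m;\vt\,)$. Suppose that for $0<k<m$ it is solvable with exponent $P_k$ on some open annulus $V_k'\subset V_k$. Then $M\cong M(\vP,\vS,\vt\,)$ for some $\vS$. In particular $M$ is solvable.

\textup{(3)} Two choices of $\vS$ give isomorphic modules if and only if their $k$th components differ by a factor in $K^\times$ for every $k$.
\end{Theorem}

\begin{proof}
(1) The type can be read off from the $H_k$. On $V_k$ the bundle is isomorphic to $E(P_k)$. By Lemma~\ref{lem:euler}, it determines $P_k$ up to $\sim$ and is solvable at every $r\ne|t_1|,\dots,|t_m|$. Lemma~\ref{lem:closed} covers the remaining radii.

(2) Let $\cE$ be a bundle as in the definition of the type. Let $U'_k\subset U_k$ be the union of $V'_{k-1}$, $V'_k$ and the region between them, where $V_0'=V_0$ and $V'_m=V_m$. For $0<k<m$, Theorem~\ref{thm:CM} identifies $\cE|_{V'_k}$ with $(\cO^n,\theta+N_k)$, where $N_k$ is constant with characteristic polynomial $P_k$. The latter connection is defined on all of $\proj^1$, with poles only at $0$ and $\infty$.

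We extend $\cE|_{U'_k}$ toward $0$ by $(\cO^n,\theta+N_{k-1})$ if $k>1$, and toward $\infty$ by $(\cO^n,\theta+N_k)$ if $k<m$. This produces a module of type $(P_{k-1},P_k;t_k)$. By Proposition~\ref{prop:rigid} it is isomorphic to $H_k$ over $K(x)$. Thus we get a horizontal map $u_k\colon H_k\to\cE$, meromorphic on $U'_k$ and invertible away from $0$, $t_k$, $\infty$.

On $V'_k$ the composite $\psi_k^+u_k^{-1}u_{k+1}(\psi_{k+1}^-)^{-1}$ is a horizontal automorphism of $E(P_k)$. By Lemma~\ref{lem:euler} it is an element $S_k\in R_{P_k}^\times$. For this $\vS$, the $u_k$ glue to a meromorphic isomorphism $\cE(\vP,\vS,\vt\,)\to\cE$ on $\proj^1$, which is rational.

(3) An isomorphism restricts to a meromorphic horizontal automorphism $u_k$ of $H_k|_{U_k}$. By Lemma~\ref{lem:euler}, $\psi_k^\mp u_k(\psi_k^\mp)^{-1}$ is constant on $V_{k-1}$, respectively $V_k$. So $u_k$ extends over the two discs on which $\psi_k^\mp$ are defined. It is then meromorphic on $\proj^1$, and is a scalar by Proposition~\ref{prop:rigid}. Hence $S_k$ changes by the scalar $u_k/u_{k+1}$. Conversely, any $m-1$ nonzero scalars have this form.
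\end{proof}

By (2), replacing $\vP$ by an equivalent chain only changes the coordinates $\vS$. We need this change explicitly in \S\ref{sec:fixed}. Suppose that $P_1,\dots,P_{m-1}$ have simple roots, so that $S_k$ is a function on the roots of $P_k$. Put $q_k=t_k/t_{k+1}$. For a root $\sigma$ of $P_k$, define the symbol
\[
 W_k(\sigma)=\frac{\prod_\alpha\Gamma(1+\sigma-\alpha)\prod_\beta\Gamma(\sigma-\beta)}
 {\prod_{\lambda\ne\sigma}\Gamma(\sigma-\lambda)\Gamma(1+\sigma-\lambda)} .
\]
Here and below $\alpha$, $\lambda$, $\beta$ run over the roots of $P_{k-1}$, $P_k$, $P_{k+1}$, with multiplicities. None of the arguments is an integer. We only use quotients $\Gamma(w+j)/\Gamma(w)$ with $j\in\Z$, which are defined in $\Q_p^\times$ by the rule $\Gamma(w+1)=w\Gamma(w)$.

\begin{Proposition}\label{prop:shift}
Replace $\vP$ by an equivalent chain, and mark the new data by a tilde. The module $M(\vP,\vS,\vt\,)$ is unchanged if we put
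\[
 \wt S_k(\wt\sigma)=q_k^{\wt\sigma-\sigma}\,\frac{\wt W_k(\wt\sigma)}{W_k(\sigma)}\,S_k(\sigma).
\]
\end{Proposition}

\begin{proof}
It is enough to raise one root $\sigma$ of one $P_k$ by $1$. Let $d$ be its multiplicity. Since $x(\theta-\sigma)=(\theta-\sigma-1)x$, there are horizontal maps
\[
 a\colon\wt H_{k+1}\to H_{k+1},\ \ \wt e\mapsto(\theta-\sigma)^de,\qquad
 b\colon H_k\to\wt H_k,\ \ e\mapsto(\theta-\sigma-1)^d\,\wt e .
\]
One of them is absent if $k=0$ or $m$. Comparing leading coefficients, we find
\[
 \psi^+_{k+1}a=(z-\sigma)^d\,\wt\psi^+_{k+1},\qquad
 \wt\psi^-_kb=(z-\sigma-1)^d\,\psi^-_k .
\]
The two factors are units by disjointness, so $a$ and $b$ are isomorphisms over $K(x)$. Transporting \eqref{eq:glue} by them gives
\[
 \wt S_{k+1}=(z-\sigma)^{-d}S_{k+1},\qquad \wt S_{k-1}=(z-\sigma-1)^{-d}S_{k-1}.
\]

If $0<k<m$, then $d=1$. Write $\psi[\lambda]$ for the component at a root $\lambda$, and put $P^\circ=P_k/(z-\sigma)$. For $\lambda\ne\sigma$, the leading coefficients give
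\begin{align*}
 \psi^-_{k+1}[\lambda]\,a&=(\lambda-\sigma)\,\wt\psi^-_{k+1}[\lambda],&
 \psi^-_{k+1}[\sigma]\,a&=\frac{x}{t_{k+1}}\frac{P_{k+1}(\sigma)}{P^\circ(\sigma+1)}\,\wt\psi^-_{k+1}[\sigma+1],\\
 \wt\psi^+_k[\lambda]\,b&=(\lambda-\sigma-1)\,\psi^+_k[\lambda],&
 \wt\psi^+_k[\sigma+1]\,b&=\frac{t_k}{x}\frac{P_{k-1}(\sigma+1)}{P^\circ(\sigma)}\,\psi^+_k[\sigma].
\end{align*}
Therefore $\wt S_k(\lambda)=(\lambda-\sigma)(\lambda-\sigma-1)S_k(\lambda)$ and
\[
 \wt S_k(\sigma+1)=q_k\frac{P_{k-1}(\sigma+1)P_{k+1}(\sigma)}{P^\circ(\sigma)P^\circ(\sigma+1)}\,S_k(\sigma).
\]
Each of these four rules agrees with the stated formula.
\end{proof}

\section{Frobenius pull-back}\label{sec:frob}

Let $\varphi(x)=x^p$. For an exponent $P$, let $P^\varphi(w)=p^nP(w/p)$ be the exponent whose roots are those of $P$ multiplied by $p$. This operation takes chains to chains. We identify $R_{P^\varphi}$ with $R_P$ by $w=pz$. Then $\varphi^*E(P)=E(P^\varphi)$.

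The restriction of Morita's $\Gamma_p$ to $p\Z_p$ extends to an analytic function on $|w|<p^{-1/p-1/(p-1)}$ \cite{Dw2}. This radius is greater than $1/p$, as $p$ is odd. On this disc
\begin{equation}\label{eq:gamma}
 \Gamma_p(w+p)=-\Gamma_p(w)\prod_{i=1}^{p-1}(w+i),\qquad \Gamma_p(w)\Gamma_p(-w)=1 .
\end{equation}
Fix $b\in|K^\times|$ with $1<b<p^{1-1/p-1/(p-1)}$. Then
\[
 \Gamma_P(z)=\prod_{P(\sigma)=0}\Gamma_p\bigl(p(z-\sigma)\bigr),
\]
with roots counted with multiplicities, is an invertible analytic function on $|z|\le b$. By Taylor expansion at the roots, it defines a unit in $R_Q$ for every exponent $Q$.

For $\rho<1$ put
\[
 X(\vt,\rho)=\{x\in\proj^1 : |x-t_k|\ge\rho|t_k|\text{ for all }k\}.
\]
Let $\rho_0=b^{-1/p}$. Since $\rho_0>p^{-1/(p-1)}$, we have $|x^p-1|=|x-1|^p\ge1/b$ on $X(1,\rho_0)$.

The next proposition is in substance due to Dwork \cite{Dw1,Dw3}; see also \cite{Ke2,AH}. We need the constants at $0$ and at $\infty$ for one and the same map, so we give a direct proof.

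\begin{Proposition}\label{prop:dwork}
There is a horizontal isomorphism
$G\colon H(P^\varphi,Q^\varphi)\to\varphi^*H(P,Q)$ on $X(1,\rho_0)$ such that
\[
 (\varphi^*\psi^\pm)\circ G=\frac{\Gamma_Q(z)}{\Gamma_P(z)}\,\psi^\pm .
\]
\end{Proposition}

\begin{proof}
Put $g_0=\Gamma_Q/\Gamma_P$ and
\[
 g_{i+1}(z)=g_i(z)\,\frac{Q^\varphi(pz+i)}{P^\varphi(pz+i+1)}\qquad(0\le i\le p-2).
\]
The denominators do not vanish on $|z|\le b$, so all $g_i$ are analytic there. By \eqref{eq:gamma},
\begin{equation}\label{eq:close}
 Q^\varphi(pz+p-1)\,g_{p-1}(z)=Q^\varphi(pz)\,g_0(z+1).
\end{equation}

Let $y=x^p$ be the coordinate for $H(P,Q)$, and put $\theta_y=y\,d/dy$ and $u=1/(1-y)$. We have $\theta_yu=u^2-u$. By \eqref{eq:C}, the coordinates of $\theta_y^le$ are polynomials in $\Z_p[u]$ of degree at most $l$. They are thus bounded by $b^l$ on $X(1,\rho_0)$. So the Taylor series of $g_i$ gives a uniformly convergent section $g_i(\theta_y)e$. Define
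\[
 \eta=\sum_{i=0}^{p-1}x^i\,g_i(\theta_y)\,e ,
\]
a section of $\varphi^*H(P,Q)$ on $X(1,\rho_0)$ with at most a pole at $\infty$.

Let $c=c^\pm$. Then $(\varphi^*\psi^\pm)(\eta)=\sum_la_lx^l$, where $a_{pj+i}=g_i(z+j)c_j$ for $0\le i<p$. We claim that
\[
 P^\varphi(pz+l+1)\,a_{l+1}=Q^\varphi(pz+l)\,a_l\qquad(l\in\Z).
\]
For $l\not\equiv-1\bmod p$ this is the definition of the $g_i$. For $l=pj+p-1$, the left side is
\[
 p^nP(z+j+1)\,c_{j+1}\,g_0(z+j+1)=Q^\varphi(pz+pj)\,g_0(z+j+1)\,c_j
\]
by \eqref{eq:rec}. This equals the right side by \eqref{eq:close}.

For $c^-$ we have $a_l=0$ when $l<0$. For $c^+$ we have $a_l=0$ when $l>0$, because $g_1,\dots,g_{p-1}$ are divisible by $Q(z)$. In both cases $a_0=g_0(z)$. By the uniqueness of the solutions of the recursion,
\[
 (\varphi^*\psi^\pm)(\eta)=g_0(z)\,\psi^\pm(e),
\]
where the right side refers to $H(P^\varphi,Q^\varphi)$.

It follows that $P^\varphi(\theta)\eta=xQ^\varphi(\theta)\eta$ on $|x|<1$, and hence on the connected set $X(1,\rho_0)$. So $e\mapsto\eta$ defines a horizontal map $G$ with the stated property. That property shows that $G$ is regular and invertible near $0$ and $\infty$. Therefore it is invertible everywhere on $X(1,\rho_0)$.
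\end{proof}

\begin{Remark}
In rank $1$ everything is elementary. For $P=z$ and $Q=z-\kappa$, the map $G$ is the multiplication by $\Gamma_p(-p\kappa)\bigl((1-x)^p/(1-x^p)\bigr)^\kappa$. Its values at $0$ and $\infty$ are equal. The proposition gives them as $\Gamma_p(-p\kappa)$ and $1/\Gamma_p(p\kappa)$, in agreement with \eqref{eq:gamma}.
\end{Remark}

Write $\vt^{\,p}=(t_1^p,\dots,t_m^p)$.

\begin{Theorem}\label{thm:frob}
There is a horizontal isomorphism
\[
 \cE(\vP^\varphi,\vS^\varphi,\vt\,)\cong\varphi^*\cE(\vP,\vS,\vt^{\,p})
 \quad\text{on }X(\vt,\rho_0),
\]
where
\begin{equation}\label{eq:frob}
 S_k^\varphi(pz)=S_k(z)\,\frac{\Gamma_{P_{k-1}}(z)\,\Gamma_{P_{k+1}}(z)}{\Gamma_{P_k}(z)^2}.
\end{equation}
\end{Theorem}

\begin{proof}
The covering attached to $\vt$ is the inverse image under $\varphi$ of the covering attached to $\vt^{\,p}$. Substituting $x/t_k$ for $x$ in Proposition~\ref{prop:dwork}, we get an isomorphism $G_k$ between the $k$th pieces on $U_k\cap X(\vt,\rho_0)$. On $V_k$, the pieces of the right side are glued by $\varphi^*\psi_k^+=S_k\,\varphi^*\psi_{k+1}^-$. Composed with $G_k$ and $G_{k+1}$, this rule becomes
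\[
 \frac{\Gamma_{P_k}}{\Gamma_{P_{k-1}}}\,\psi_k^+
 =S_k\,\frac{\Gamma_{P_{k+1}}}{\Gamma_{P_k}}\,\psi_{k+1}^- ,
\]
which is \eqref{eq:glue} for $\vS^\varphi$.
\end{proof}

The factor in \eqref{eq:frob} does not depend on $\vt$. Every chain is equivalent to one with all roots in $p\Z_p$. So the theorem also provides a Frobenius antecedent of every module in Theorem~\ref{thm:class}.

\section{Painlev\'e VI and Heun's equation}\label{sec:schl}

In this section $m=2$ and $\vt=(t,1)$. Put $R=R_{P_1}$ and $S=S_1$. We use the basis $1,z,\dots,z^{n-1}$ of $R$, in which $z$ acts by $Z=C_{P_1}$. Let $\delta$ be the vector field on $\{|t|<1\}\times R^\times$ given by
\[
 \delta t=t,\qquad \delta S=ZS .
\]
Its integral curves are $S=s\,t^Z$ with $s$ constant.

\begin{Theorem}\label{thm:schl}
There is an analytic function $\tau(t,S)$ on $\{|t|<1\}\times R^\times$, with $\tau(0,S)=1$, which has the following properties.

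\textup{(1)} For $t\ne0$, the bundle $\cE(\vP,S,\vt\,)$ has degree $0$. It is trivial if and only if $\tau(t,S)\ne0$.

\textup{(2)} Where it is trivial, the connection has in a global frame the matrix
$A=A_0/x+A_t/(x-t)+A_1/(x-1)$. The matrices $\tau^nA_0$, $\tau^nA_t$, $\tau^nA_1$ are analytic on all of $\{|t|<1\}\times R^\times$.

\textup{(3)} They satisfy the Schlesinger equations
\[
 \delta A_0=[A_0,A_t],\qquad \delta A_1=\frac t{t-1}[A_1,A_t],\qquad A_0+A_t+A_1=C_{P_2}.
\]
At $t=0$ we have $A_0=S^{-1}C_{P_0}S$ and $A_0+A_t=Z$.
\end{Theorem}

For $n=2$ these equations are Painlev\'e VI, and the values at $t=0$ are the boundary conditions of \cite{Ji}.

\begin{proof}
Let $\Psi_1(x/t)$ and $\Psi_2(x)$ be the matrices of $\psi_1^+$ and $\psi_2^-$. They equal $1$ at $x=\infty$ and $x=0$, respectively. The transition matrix from $U_2$ to $U_1$ is
\[
 J=J_-J_+,\qquad J_-=\Psi_1(x/t)^{-1}S,\qquad J_+=\Psi_2(x).
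\]
Here $J_-$ is invertible on $U_2$ and $J_+$ is invertible on $U_1$. Taking determinants, we see that the bundle has degree $0$.

Take $r\in|K^\times|$ with $r<1$. Let $\Omega$ be the product of $\{|t|\le r^2\}$ and an affinoid subdomain of $R^\times$. Let $\cA$ be the Banach $\cO(\Omega)$-module of $K^n$-valued analytic functions on $\Omega\times\{|x|=r\}$. Write $\cA=\cA_+\oplus\cA_-$ according to nonnegative and negative powers of $x$, with projections $\Pi_\pm$. For a matrix function $F$, let $T(F)=\Pi_-F$, acting on $\cA_-$. The operators $T(J_\pm)$ have the inverses $T(J_\pm^{-1})$, and
\[
 T(J)=T(J_-)T(J_+)(1+\cK),\qquad
 \cK=T(J_+)^{-1}T(J_-)^{-1}\,\Pi_-J_-\Pi_+J_+ .
\]
The operator $\Pi_-J_-\Pi_+$ is a limit of operators of finite rank, so $\cK$ is completely continuous. By Fredholm theory \cite{Se,Co}, $\tau=\det(1+\cK)$ belongs to $\cO(\Omega)$. It vanishes exactly where $1+\cK$ has a kernel, and $\tau\cdot(1+\cK)^{-1}$ extends to a continuous $\cO(\Omega)$-linear operator. The matrix of $\cK$ in the monomial basis does not depend on $r$ or $\Omega$, so $\tau$ is defined on $\{|t|<1\}\times R^\times$. At $t=0$ we have $J_-=S$ and $\cK=0$.

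The kernel of $T(J)$ is the space of global sections that vanish at $\infty$. A bundle of degree $0$ is trivial if and only if this space is zero. This proves (1).

Where $\tau\ne0$, put $Y_-=1-T(J)^{-1}\Pi_-J$ and $Y_+=JY_-$. Then $Y_+$ has no negative powers of $x$, and $\tau Y_\pm$ are analytic in $(t,S)$. The relation $Y_+=JY_-$ extends $Y_+$ to $U_1$ and $Y_-$ to $U_2$. The function $\det Y_+/\det J_+=\det J_-\det Y_-$ is regular on $\proj^1$, so it is the constant $\det S$. Hence $(Y_+,Y_-)$ is a global frame. By \eqref{eq:C}, the residues in this frame are
\begin{gather*}
 A_0=Y_+(0)^{-1}C_{P_0}Y_+(0),\qquad A_t=Y_+(t)^{-1}(Z-C_{P_0})Y_+(t),\\
 A_1=Y_-(1)^{-1}(C_{P_2}-Z)Y_-(1).
\end{gather*}
Cramer's rule now gives (2). The sum of the residues is $C_{P_2}$ because $Y_-(\infty)=1$. At $t=0$ we have $Y_-=1$ and $Y_+(0)=S$, which gives the initial values.

Finally put $\Phi=\Psi_2Y_-=S^{-1}\Psi_1Y_+$. Then $(Z+\theta)\Phi=\Phi\,xA$. The matrix
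$B=\Phi^{-1}\delta\Phi=Y_-^{-1}\delta Y_-$ is regular on $U_2$ and vanishes at $\infty$. Since $Z+\theta+\delta$ annihilates $S^{-1}\Psi_1(x/t)$, we also have
\[
 xA+B=Y_+^{-1}(\theta+\delta)Y_+ ,
\]
which is regular on $U_1$. Hence $B=-tA_t/(x-t)$. The two equations for $\Phi$ imply $\delta(xA)=\theta B+[xA,B]$. Its value at $x=0$ and its residue at $x=1$ are the equations in (3).
\end{proof}

Now let $n=2$ and let $P_1$ have simple roots. Let $\alpha_i$, $\sigma_i$, $\beta_i$ be the roots of $P_0$, $P_1$, $P_2$. Suppose that $\kappa_t=\sum(\sigma_i-\alpha_i)$ and $\kappa_1=\sum(\beta_i-\sigma_i)$ are not integers. Consider the Heun equations with local exponents
\[
 (\alpha_1,\alpha_2),\quad(0,\kappa_t),\quad(0,\kappa_1),\quad(1-\beta_1,1-\beta_2)
 \qquad\text{at }0,\ t,\ 1,\ \infty .
\]
They depend on one accessory parameter. Note that $\tau$ is unchanged when $S$ is multiplied by a scalar.

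\begin{Corollary}\label{cor:heun}
Let $0<|t|<1$. The accessory parameters for which the equation is solvable and has exponent $P_1$ on $|t|<|x|<1$ are in bijection with the zeros of $\tau(t,\cdot)$ on $R^\times/K^\times\cong K^\times$.
\end{Corollary}

\begin{proof}
The connection $\cE=\cE(\vP,S,\vt\,)$ is irreducible. Indeed, on $V_1$ a horizontal line subbundle must be one of the two nonisomorphic summands of $E(P_1)$. It would then extend to a horizontal subbundle of $H_2$ on $\proj^1$, contrary to Proposition~\ref{prop:rigid}.

If $\tau=0$, then $\cE\cong\cO(d)\oplus\cO(-d)$ with $d\ge1$. The connection induces a nonzero map $\cO(d)\to\cO(-d)\otimes\Omega^1(\log)=\cO(2-d)$. So $d=1$ and this map is an isomorphism. The section of $\cO(1)$ that vanishes at $\infty$ therefore satisfies a second order Fuchsian equation with no further singular point. This is a Heun equation with the given exponents, and it is solvable by Theorem~\ref{thm:class}(1).

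Conversely, let $v$ be the generator of the module of such a Heun equation. Take the bundle spanned by $v$ and $x(x-t)(x-1)\,dv/dx$ on the affine line, and by $xv$ and $\theta(xv)$ near $\infty$. It contains $\cO(1)$, and shows that the module is of type $(P_0,P_2;\vt\,)$. By Theorem~\ref{thm:class}, the module is $M(\vP,S,\vt\,)$ for a unique $S$ modulo $K^\times$. At each pole, the residues of the two bundles have the same eigenvalues, no two of which differ by a nonzero integer. So the two bundles coincide, and $\tau(t,S)=0$. The two constructions are inverse to each other, as the subbundle $\cO(1)$ is unique.
\end{proof}

\begin{Remark}
The first coefficients of $\Psi_1$ and $\Psi_2$ are determined by \eqref{eq:C}, and give
\[
 \tau=1+t\sum_{\lambda,\mu}\frac{S(\mu)}{S(\lambda)}\,
 \frac{P_0(\lambda)P_2(\mu)}{P_1'(\lambda)P_1'(\mu)(1+\mu-\lambda)^2}+O(t^2),
\]
where $\lambda$, $\mu$ run over the roots of $P_1$. No term of the sum vanishes. Thus for small $t\neq0$ the function $\tau(t,\cdot)$ is not a monomial, and so it does have zeros.
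\end{Remark}

\section{Frobenius structures}\label{sec:fixed}

We return to arbitrary $m$ and $n$. Fix $f\ge1$ and put $N=p^f-1$. Let $\vP$ be a chain with all roots in $N^{-1}\Z$, such that $P_1,\dots,P_{m-1}$ have simple roots. Let $K_0\subset K$ be the completion of the maximal unramified extension of $\Q_p$. Let $F$ be the $f$th power of its Frobenius automorphism, with fixed field $\Q_{p^f}$.

Choose $s_k(\sigma)\in K_0^\times$ for $0<k<m$ and each root $\sigma$ of $P_k$. For $0<|\xi_1|<\dots<|\xi_m|$ put
\[
 \cE_s(\vec\xi\,)=\cE(\vP,\vS,\vt\,),\qquad t_k=\xi_k^N,\qquad
 S_k(\sigma)=s_k(\sigma)\,(\xi_k/\xi_{k+1})^{N\sigma}.
\]
For $m=2$ and $\xi_2=1$ this is an integral curve of $\delta$, hence a solution of the Schlesinger equations. We say that the family $\cE_s$ {\it has a Frobenius structure\/} if, for every $\vec\xi$, the connections $(\varphi^f)^*\cE_{Fs}(\vec\xi^{\,p^f})$ and $\cE_s(\vec\xi\,)$ are isomorphic on $X(\vt,\rho)\setminus\{0,\infty\}$ for some $\rho<1$.

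For $w\in N^{-1}\Z\setminus\Z$ we have $p^fw-w\in\Z$, so we can define
\[
 \gamma(w)=\frac{\Gamma(w)}{\Gamma(p^fw)}\prod_{j=1}^f\Gamma_p(p^jw)\in\Q_p^\times,
 \qquad \nu(w)=\sum_{j=0}^{f-1}\{p^jw\}.
\]
Here $\{\ \}$ is the fractional part.

\begin{Theorem}\label{thm:fixed}
\textup{(1)} The family $\cE_s$ has a Frobenius structure if and only if there are $c_k\in K_0^\times$ such that, for all $k$ and $\sigma$,
\[
 \frac{s_k(\sigma)}{F(s_k(\sigma))}
 =c_k\,\frac{\prod_\alpha\gamma(\sigma-\alpha)\prod_\beta\gamma(\sigma-\beta)}
 {\prod_{\lambda\ne\sigma}\gamma(\sigma-\lambda)^2}.
\]

\textup{(2)} Such an $s$ exists if and only if, for each $k$, the number
\[
 \sum_\alpha\nu(\sigma-\alpha)+\sum_\beta\nu(\sigma-\beta)-2\sum_{\lambda\ne\sigma}\nu(\sigma-\lambda)
\]
is the same for all roots $\sigma$ of $P_k$. In that case the ratios $s_k(\sigma)/s_k(\lambda)$ are determined exactly up to multiplying each $s_k(\sigma)$ by an element of $\Q_{p^f}^\times$.
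\end{Theorem}

\begin{proof}
(1) Apply Theorem~\ref{thm:frob} $f$ times. On some $X(\vt,\rho)$, it identifies $(\varphi^f)^*\cE_{Fs}(\vec\xi^{\,p^f})$ with the glued bundle whose roots are the $p^f\sigma$ and whose gluing constants are
\[
 F(s_k(\sigma))\Bigl(\frac{\xi_k}{\xi_{k+1}}\Bigr)^{Np^f\sigma}
 \prod_{j=1}^f
 \frac{\prod_\alpha\Gamma_p(p^j(\sigma-\alpha))\prod_\beta\Gamma_p(p^j(\sigma-\beta))}
 {\prod_{\lambda\ne\sigma}\Gamma_p(p^j(\sigma-\lambda))^2}.
\]
Move the roots back from $p^f\sigma$ to $\sigma$ by Proposition~\ref{prop:shift}. We have
\[
 \frac{\Gamma(1+w)}{\Gamma(1+p^fw)}=p^{-f}\frac{\Gamma(w)}{\Gamma(p^fw)},
 \qquad Np^f\sigma-N^2\sigma=N\sigma .
\]
So the result is $\cE_{s'}(\vec\xi\,)$, where $s'_k(\sigma)$ is $p^{-f}F(s_k(\sigma))$ times the quotient of $\gamma$'s in the statement.

It remains to see that $\cE_{s'}(\vec\xi\,)\cong\cE_s(\vec\xi\,)$ on $X(\vt,\rho)\setminus\{0,\infty\}$ only if $s'_k/s_k$ is constant for each $k$. The converse is Theorem~\ref{thm:class}(3). As in the proof of that statement, an isomorphism gives a horizontal automorphism $u_k$ of $H_k$ outside the disc $|x/t_k-1|<\rho$.

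The module $H_k$ is solvable, and its local exponents at $t_k$ are rational. Take the basis of Theorem~\ref{thm:transfer} on $0<|x/t_k-1|<1$. The computation in Lemma~\ref{lem:euler} shows that on $\rho<|x/t_k-1|<1$ the matrix of $u_k$ is a Laurent polynomial in $x/t_k-1$. So $u_k$ is meromorphic on $\proj^1$, and is a scalar. Hence $s'_k/s_k$ is constant.

(2) Let $v$ be the valuation with $v(p)=1$. We claim that
\begin{equation}\label{eq:val}
 v(\gamma(w))=\nu(w)-\frac{Nw}{p-1}.
\end{equation}
The values of $\Gamma_p$ are units. Let $0<w<1$ and $a=Nw$. Then $\Gamma(p^fw)/\Gamma(w)=\prod_{i=1}^a(p^fw-i)$ has the same valuation as $a!$, since $a<p^f$. The sum of the $p$-adic digits of $a$ is $(p-1)\nu(w)$, so Legendre's formula gives \eqref{eq:val}. Replacing $w$ by $w+1$ changes the left side by $v(w)-v((p^fw)_{p^f})=-N/(p-1)$. So \eqref{eq:val} holds for all $w$.

The sum $\sum_\alpha(\sigma-\alpha)+\sum_\beta(\sigma-\beta)-2\sum_\lambda(\sigma-\lambda)$ does not depend on $\sigma$. By \eqref{eq:val}, the condition in (2) therefore says that $c_k$ can be chosen so that the right side in (1) is a unit for every $\sigma$. The map $u\mapsto u/F(u)$ on $K_0^\times$ has kernel $\Q_{p^f}^\times$, and its image is the group of units. Both assertions follow.
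\end{proof}

\begin{Remark}
Suppose that $-1$ is a power of $p$ modulo the common denominator of the roots. Then $\nu(w)=\nu(-w)=f/2$ for all the differences $w$ that occur, and the condition in (2) holds.
\end{Remark}

\end{document}
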